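\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gc}{\gamma}
\newcommand{\gC}{\Gamma}
\newcommand{\gd}{\delta}
\newcommand{\gl}{\lambda}
\newcommand{\go}{\omega}
\newcommand{\ser}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Homology localization of a free group]
{Asphericity and length of the homology localization of a free group}
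\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a subring of $\qq$, let $F$ be a free group, and let $EF$ be its
Bousfield $HR$-localization. For $R=\zz$ this is the last term of the
transfinite tower of universal relative central extensions that starts from
$F\to1$. We prove that $H_n(EF;\zz)=0$ for all $n\ge2$. Thus the homology
localization of a wedge of circles is aspherical. It follows that the
$R$-homology localization of any connected space is obtained by applying $E$
in each degree to its Kan loop group.

We also show that the finitely generated subgroups of $EF$ are virtually
free-by-cyclic, and that the tower of a non-abelian free group has length at
least $\go^{\go}$. The previous lower bound was $\go+\go$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent
Suppose that the image of a homomorphism $\gC\to G$ generates $G$ as a normal
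subgroup. Farjoun and Segev \cite[Theorem 5.4]{FS} identify its free normal
closure with the universal central extension of $G$ relative to $\gC$, whose
kernel is the relative Schur multiplier $H_2(G,\gC)$. They show that for finite
groups the tower obtained by repeating this step stops. For general groups they
expect a close relation with Bousfield's constructions and with the towers of
homotopy theory. We study the basic infinite case, in which $\gC$ is free and
$G=1$. It turns out that the tower, continued through the ordinals, determines
the homology localization of all connected spaces.

We first fix the terminology, following \cite{B1}. The letter $R$ always
denotes a subring of $\qq$.

\begin{Def}
A homomorphism of groups is an {\it $HR$-map} if it is bijective on $H_1(-;R)$
and surjective on $H_2(-;R)$. A group $L$ is {\it $HR$-local} if every $HR$-map
induces a bijection on $\Hom(-,L)$. Every group $\gC$ has an essentially unique
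$HR$-map to an $HR$-local group, its {\it $HR$-localization}
\[
\gC\longrightarrow E\gC=E^R\gC .
\]
The {\it lower $R$-central series} of a group $L$ starts at $\gc^R_1=L$, has
$\gc^R_{\ga+1}=\ker\big(\gc^R_\ga\to(\gc^R_\ga/[\gc^R_\ga,L])\otimes R\big)$,
and takes intersections at limit ordinals. The {\it $HR$-length} of $\gC$ is
the least $\ga$ with $\gc^R_\ga(E\gC)=1$.
\end{Def}

The groups $E\gC/\gc^R_\ga$ form Bousfield's tower \cite{B2}. For $R=\zz$ each
successor step is the universal central extension relative to $\gC$ (see
\cite[\S2]{IM1}), and the finite stages form the normal closures tower of
$\gC\to1$. The group $E(\pi_1X)$ is the fundamental group of the $R$-homology
localization of a connected space $X$.

\setcounter{subsection}{1}
\subsection{The localization of a free group}
For a free group $F$ the definition gives $H_1(EF;R)$ and $H_2(EF;R)$, but it
says nothing about higher homology. The vanishing of the higher homology is
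equivalent to the asphericity of the localization of a wedge of circles. For
$R=\qq$ this question is recorded in \cite[\S10]{I}. We answer it for every $R$
(see \S\ref{sect main}).

\setcounter{prop}{2}
\begin{thm}\label{thm A}
Let $F$ be a free group of any rank. Then
\begin{enumerate}
\item $H_n(EF;\zz)=0$ for all $n\ge2$, and $K(F,1)\to K(EF,1)$ is the
$R$-homology localization of the wedge of circles $K(F,1)$;
\item $EF$ is bi-orderable, it contains no copy of $\zz^2$, and its finitely
generated subgroups are virtually free-by-cyclic.
\end{enumerate}
\end{thm}

The result fails if the tower is stopped at $\go$: the pronilpotent completion
of a free group of rank two has uncountable $H_2$ (\cite{B2, IM2}).

Every connected homotopy type is described by a free simplicial group, so
Theorem \ref{thm A} has a consequence for all spaces. In \S\ref{sect spaces} we
prove:

\begin{thm}\label{thm B}
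Let $X$ be a reduced simplicial set and let $GX$ be its Kan loop group. Then
$X\to\overline W E(GX)$, with $E$ applied in each degree, is the $R$-homology
localization of $X$.
\end{thm}

\noindent
This is the counterpart, for homology localization, of the description of the
$R$-completion of a space through the completion of $GX$
(\cite[Ch.~IV]{BK}).

\setcounter{subsection}{4}
\subsection{The length of the tower}
Bousfield \cite{B2} showed that the $H\zz$-length of a non-abelian free group
exceeds $\go$. Ivanov and Mikhailov raised the bound to $\go+2$ in \cite{IM1},
and to $\go+\go$, for all $R$, in \cite{IM3}. In \S\ref{sect length} we prove:

\setcounter{prop}{5}
\begin{thm}\label{thm C}
The $HR$-length of a non-abelian free group is at least $\go^{\go}$.
\end{thm}

Our methods leave two natural points open.

\begin{question}
Is this length equal to $\go^\go$? Is the mod $p$ homology localization of a
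wedge of circles aspherical?
\end{question}

\setcounter{subsection}{7}
\subsection{An outline of the paper}
Central extensions do not preserve homological dimension, so we approach $EF$
through a different tower. Its layers lie in modules that are {\it complete}
(built from trivial modules by extensions and limits) and {\it regular}
(embedded in a vector space over the division ring of the group). Taking
regular layers is in the spirit of the torsion-free derived series of Cochran
and Harvey \cite{CH}. The difficulty is to have both properties at once, since
the groups concerned are not residually nilpotent. The main new construction,
in \S\ref{sect modules}, carries such a module from $G$ to a semidirect product
$M\rtimes G$.

In \S\ref{sect fibred} we use a theorem of Kielak \cite{K} to bound the
homological dimension of the last term of our tower. In \S\ref{sect main} we
show that this term has no non-split central extension by $\qq$, and deduce
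that it is $EF$.

\section{Preliminaries: Local groups and division rings}

\noindent
Unless we say otherwise, a $G$-module is a right $\qq G$-module. A {\it cocycle}
is a function with $\gd(gh)=\gd(g)h+\gd(h)$. On a normal subgroup that acts
trivially, a cocycle is a homomorphism and satisfies $\gd(y^g)=\gd(y)g$. We
write $\gc_\ga$ for the ordinary transfinite lower central series. All orders
on groups are two-sided.

\begin{thm}[Bousfield]\label{thm Bous}\hfill
\begin{enumerate}
\item The class of $HR$-local groups is closed under limits, in particular
under kernels, and under central extensions by $R$-modules
{\rm(\cite[Theorem 3.10]{B2})}.
\item A connected space $X$ is local for $R$-homology if and only if every
$\pi_nX$ is an $HR$-local group and, for $n\ge2$, an $H\zz$-local
$\pi_1X$-module {\rm(\cite[Theorem 5.5]{B1})}.
\item If $\gC$ is finitely generated, then $E^{\zz}\gC/\gc_\go$ is the
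pronilpotent completion $\widehat\gC$ {\rm(\cite[Proposition 3.14]{B2})}.
\end{enumerate}
\end{thm}

Local modules are recalled in \S\ref{sect spaces}. Note that $HR$-local groups
are $H\zz$-local.

\begin{Def}
A $G$-module $V$ is {\it complete} if it is the last term of an inverse system
$(V^{(\ga)})_{\ga\le\tau}$, indexed by ordinals, such that $V^{(0)}=0$, each
$V^{(\ga+1)}\to V^{(\ga)}$ is onto with $G$ acting trivially on the kernel, and
$V^{(\gl)}=\varprojlim_{\ga<\gl}V^{(\ga)}$ at limit ordinals.
\end{Def}

All the maps in such a system are onto. By refining the system we may allow its
kernels to be complete rather than trivial. In particular, products and
extensions of complete modules are complete. A non-zero complete module maps
onto the trivial module $\qq$ with complete kernel.

\begin{lemma}\label{lem complete}
Let $V$ be a complete $G$-module.
\begin{enumerate}
\item If $X$ is a $G$-module, $n\ge1$ and $H_n(G;X)=0$, then
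$\Ext^n_{\qq G}(X,V)=0$.
\item If $G=EF$ with $F$ free, then every cocycle $F\to V$ extends uniquely to
$EF$. Cocycles on $EF$ lift along surjections of complete modules.
\end{enumerate}
\end{lemma}
\begin{proof}
(1):\quad For a trivial module $A$ we have
$\Ext^n(X,A)=\Hom(H_n(G;X),A)=0$. Replacing $X$ by a syzygy, we may take $n=1$.
Given an extension of $X$ by $V$, we choose compatible splittings of its
pushouts along the maps $V\to V^{(\ga)}$. At a successor the obstruction lies
in $\Ext^1(X,A)$ for a trivial $A$. At a limit ordinal we take the limit of the
earlier splittings. (This is the dual Eklof lemma of \cite{ET}.)

(2):\quad By Theorem \ref{thm Bous}(1) the group $V\rtimes EF$ is $HR$-local,
which gives the first assertion. For the second, lift the cocycle on a basis of
$F$, extend it, and use uniqueness.
\end{proof}

Let $C*G$ be a crossed product of a field $C$ with a group $G$. Call an
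embedding of $C*G$ in a division ring {\it free} if, for every subgroup
$S\le G$, elements from distinct cosets $Sg$ are left linearly independent over
the division subring generated by $C*S$. If $G$ is ordered, then the embedding
in the Malcev--Neumann division ring $C\ser G$ of series with well-ordered
support is free. Orderable groups are locally indicable. We need the following
known facts.

\begin{thm}\label{thm D}
Let $G$ be locally indicable.
\begin{enumerate}
\item The Linnell ring $\DD(G)$ is a division ring, generated as such by
$\qq G$, and the embedding $\qq G\subseteq\DD(G)$ is free
{\rm(\cite{JL}; see also \cite[\S3]{OS})}.
\item The division rings generated by $C*G$ in any two free embeddings are
isomorphic over $C*G$ {\rm(\cite{H})}.
\item Let $G$ be finitely generated, and let $(K_\ga)_{\ga<\gl}$ be a descending
chain of normal subgroups with trivial intersection and locally indicable
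quotients. Then each matrix over $\qq G$ has the same rank over $\DD(G/K_\ga)$
as over $\DD(G)$, for all large $\ga<\gl$ {\rm(\cite{JL},
\cite[Theorem 1.2]{J})}.
\item If $G$ is residually {\rm(}locally indicable and amenable{\rm)}, then the
rank of a matrix under any homomorphism from $\qq G$ to a division ring is at
most its rank over $\DD(G)$ {\rm(\cite[Corollary 1.3]{J})}.
\item A homomorphism from $\qq G$ to a division ring extends to $\DD(G)$ if it
gives every matrix the same rank as $\DD(G)$ does {\rm(\cite[\S7.2]{C})}.
\item If $G$ is free, then $\DD(G)$ is a universal localization of $\qq G$, and
hence $\Tor_1^{\qq G}(\DD(G),\DD(G))=0$ {\rm(\cite{L}, \cite[Ch.~4]{S})}.
\end{enumerate}
\end{thm}

Part (3) is usually stated for sequences. Since $G$ is countable, every cofinal
subchain contains a sequence with trivial intersection, so our form follows.

By (1) and (2), $\DD(S)\subseteq\DD(G)$ for $S\le G$. If $G$ is ordered, then
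$\DD(G)$ embeds in $\qq\ser G$, and also in the ring $\qq\ser G^-$ defined by
the reverse order. If $G$ is virtually abelian, then $\DD(G)$ is the Ore ring
of fractions of $\zz G$. If $G=K\rtimes\zz$, then $\DD(G)$ is the Ore ring of
fractions of $\DD(K)*\zz=\qq G\otimes_{\qq K}\DD(K)$. As Ore localization is
flat, in this last case
\begin{equation}\label{eq Tor}
\Tor_i^{\qq G}(X,\DD(G))\cong
\Tor_i^{\qq K}(X,\DD(K))\otimes_{\DD(K)*\zz}\DD(G).
\end{equation}

\begin{Def}
A module over a locally indicable group $G$ is {\it regular} if it embeds in a
right $\DD(G)$-vector space. A group is {\it admissible} if it is orderable and
each of its finitely generated subgroups is residually (locally indicable and
virtually abelian).
\end{Def}

For finitely generated groups this residual property is equivalent to Agol's
condition RFRS (\cite{OS}). Subgroups and products of admissible groups are
admissible. Submodules and products of regular modules are regular, and so are
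their restrictions to subgroups. Since $g-q$ is invertible in $\DD(G)$ for
$1\ne g\in G$ and $q\in\qq$, in a regular module we have
\begin{equation}\label{eq indep}
m\ne0,\ g\ne1\quad\Longrightarrow\quad
\text{$m$ and $mg$ are $\qq$-independent.}
\end{equation}

\section{Complete regular modules for semidirect products}\label{sect modules}

\noindent
Fix an ordered group $G$ and a regular $G$-module $M$. Put $G'=M\rtimes G$ and
$\DD=\DD(G)$, and write the action on $M$ as $m^g$.

For a vector space $W$, let $W\ser G$ be the space of series $\sum w_g\,g$ with
$w_g\in W$ and with well-ordered support. It is a right vector space over
$\qq\ser G$, hence over $\DD$. Every $\DD$-space embeds in some $W\ser G$.
If $M\subseteq W\ser G$ and we order $W$, then the sign of the leading
coefficient gives a $G$-invariant order on $M$. So $G'$ is orderable.

\begin{prop}\label{prop adm}
If $G$ is admissible, then so is $G'$.
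\end{prop}
\begin{proof}
A finitely generated subgroup of $G'$ lies in $M_0\rtimes T$, where $T\le G$ is
finitely generated and $M_0\le M$ is a finitely generated $\zz T$-module. Choose
a descending sequence of normal subgroups of $T$, with trivial intersection,
whose quotients $T_i$ are locally indicable and virtually abelian. These
quotients detect the elements outside $M_0$.

Let $0\ne m\in M_0$ and put $M_1=M_0/m\zz T$. For large $i$,
\[
\dim M_1\otimes\DD(T_i)\le\dim M_1\otimes\DD(T)
<\dim M_0\otimes\DD(T)\le\dim M_0\otimes\DD(T_i),
\]
with tensor products over $\zz T$. The first inequality is Theorem
\ref{thm D}(3), applied to finitely many relations of $M_1$ that span all its
relations over $\DD(T)$. The second holds because $M$ is regular, and the third
is Theorem \ref{thm D}(4).

Hence some homomorphism $M_0\to\DD(T_i)$ is non-zero on $m$. After left
multiplication by a common denominator it takes values in $\zz T_i$. The image
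of $m$ survives in $\zz\overline T$ for some finite quotient $\overline T$ of
$T_i$. So $m$ survives in $\zz\overline T\rtimes T_i$, which is locally
indicable and virtually abelian.
\end{proof}

\begin{thm}\label{thm module}
Let $Y_0$ be a non-zero complete regular $G$-module. There are complete
$G$-modules $Y_n$, $n\ge1$, and $G$-maps $Y_n\otimes M\to Y_{n+1}$, $n\ge0$,
written $y\otimes m\mapsto y\cdot m$, with the following properties.
\begin{enumerate}
\item The multiplications by elements of $M$ commute, and $Y_0\otimes M\to Y_1$
is injective.
\item Let $m\in M$ act on $Y=\prod_{n\ge0}Y_n$ by $e^m=\sum m^k/k!$. Then $Y$
is a complete $G'$-module, and so is the kernel of $Y\to Y_0$.
\item $Y$ is a regular $G'$-module.
\item Let $0\ne m\in M$ and $0\ne v\in Y$. For all but countably many
$f\in\qq[[x]]$ there is a $G'$-map $Y\to\DD(G')$ that sends $v$ to $0$ and
$v\cdot f(e^m-1)$ to $1$.
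\end{enumerate}
\end{thm}

Let $A$ be the symmetric algebra of $M$ over $\qq$. If $W$ is an $A$-module, we
let $A$ act on $W\ser G$ by
\[
\Big(\sum w_g\,g\Big)\cdot a=\sum\big(w_g\,a^{g^{-1}}\big)\,g .
\]
Then $(y\cdot a)h=(yh)\cdot a^h$ for $h\in G$. The next lemma rests on the fact
that a set which is well-ordered for an order and for its reverse is finite.

\begin{lemma}\label{lem finite}
Let $W$ be a free $A$-module. There are a set $\Lambda$ and an injective
$\DD$-linear map $j\colon W\ser G\to\qq\ser G^{\Lambda}$ such that
\[
j(y\cdot m)\in(\qq G)^{\Lambda}\qquad
\text{for all }y\in W\ser G,\ m\in M.
\]
\end{lemma}
\begin{proof}
Let $\Phi$ be the space of linear forms $\phi$ on $M$ such that, for each $m$,
the set $\{g\mid\phi(m^{g^{-1}})\ne0\}$ is well-ordered for the reverse order.
Given $m_0\ne0$, regularity provides a $G$-map
$\iota\colon M\to\DD\subseteq\qq\ser G^-$ with $\iota(m_0)=1$. Let $\phi(m)$ be
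the coefficient of $1$ in $\iota(m)$. Then $\phi(m^{g^{-1}})$ is the
coefficient of $g$ in $\iota(m)$, so $\phi\in\Phi$, and $\phi(m_0)=1$.

Thus $\Phi$ maps onto the dual of every finite dimensional subspace of $M$. It
follows that the algebra homomorphisms $\phi\colon A\to\qq$, $\phi\in\Phi$,
separate the points of $A$. Let $\Lambda$ be the set of linear forms $\ell$ on
$W$ for which there is $\phi\in\Phi$ with $\ell(wa)=\ell(w)\phi(a)$ for all $w$
and $a$. As $W$ is free, $\Lambda$ separates the points of $W$.

Define the $\ell$-th coordinate of $j$ by applying $\ell$ to each coefficient.
Then $j$ is injective and $\DD$-linear. For $y=\sum w_g\,g$, the $\ell$-th
coordinate of $j(y\cdot m)$ is
\[
\sum\ell(w_g)\,\phi(m^{g^{-1}})\,g .
\]
Its support is well-ordered for both orders, so it is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm module}]
Embed $Y_0$ in a $\DD$-space $U$ and fix $0\ne y_0\in Y_0$. The embedding
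$\DD\to U$, $d\mapsto y_0d$, sends $\qq G$ into $Y_0$.

We build a graded free $A$-module $W=\bigoplus W_n$, adding its free generators
degree by degree, together with $G$-submodules $Y_n\subseteq W_n\ser G$. Take
enough generators of degree $0$ to have $Y_0\subseteq U\subseteq W_0\ser G$.

Suppose that $Y_n$ and the generators of degree at most $n$ have been chosen.
Let $X\subseteq W_{n+1}\ser G$ be the $G$-submodule spanned by $Y_n\cdot M$, and
let $X\DD$ be its $\DD$-span. Lemma \ref{lem finite} gives an injective
$\DD$-linear map
\[
X\DD\longrightarrow\DD^{\Lambda}\longrightarrow U^{\Lambda}
\]
that sends $X$ into $Y_0^{\Lambda}$. Choose a $\DD$-basis of a complement to its
image, and add to $W$ one free generator of degree $n+1$ for each basis vector.
The inclusion $X\DD\subseteq W_{n+1}\ser G$ now extends to a $\DD$-linear
embedding of $U^{\Lambda}$ in the enlarged $W_{n+1}\ser G$. Let $Y_{n+1}$ be the
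image of $Y_0^{\Lambda}$. It is complete and contains $Y_n\cdot M$.
\smallskip

\noindent
(1):\quad The multiplications commute because $A$ is commutative. Suppose that
$\sum y_i\cdot m_i=0$, where $y_i=\sum w_{i,g}\,g\in Y_0$ and the $m_i$ are
independent. Then $\sum_i w_{i,g}\otimes m_i^{g^{-1}}=0$ in $W_0\otimes M$ for
each $g$, so all $y_i$ vanish.
\smallskip

\noindent
(2):\quad Both modules are limits of their truncations by degree. The
successive kernels are the $Y_n$, with $M$ acting trivially.
\smallskip

\noindent
(3):\quad Let $L$ be the field of fractions of $A$. Let $\Delta=L\ser G\ser u$
be the ring of Laurent series in a central variable $u$ over the twisted
Malcev--Neumann ring $L\ser G$. It is a division ring. The map
$(y_n)\mapsto\sum y_nu^n$ embeds $Y$ in the right $\Delta$-space
$(W\otimes_AL)\ser G\ser u$, and it is equivariant for
\[
\rho\colon\qq G'\to\Delta,\qquad m\mapsto e^{um},\quad g\mapsto g .
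\]
So it suffices to extend $\rho$ to $\DD(G')$.

Put $C=L\ser u$. Distinct exponentials $e^{um}$ are linearly independent, so
$\rho$ embeds the field $\DD(M)$ in $C$. For $S\le G$, the ring $C*S$ lies in
the division subring $L\ser S\ser u$, over which elements from distinct cosets
$Sg$ are independent. Thus $C*G\subseteq\Delta$ is free, and hence so is
$\DD(M)*G\subseteq\Delta$. The embedding $\DD(M)*G\subseteq\DD(G')$ is also
free, by Theorem \ref{thm D}(1) for the subgroups $M\rtimes S$. Theorem
\ref{thm D}(2) now extends $\rho$ to an embedding $\DD(G')\subseteq\Delta$.
\smallskip

\noindent
(4):\quad Put $\tilde f=f(e^{um}-1)\in C$. The map $f\mapsto\tilde f$ is
injective. If $\tilde f\notin\DD(G')$, then $v$ and $v\tilde f$ are independent
over $\DD(G')$, and the required map exists.

Suppose that $\tilde f\in\DD(G')$. By Theorem \ref{thm D}(2) we may compute
$C\cap\DD(G')$ in $C\ser G$, where $\DD(G')$ lies in $\DD(M)\ser G$. Hence
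$\tilde f\in\DD(M)$, that is, $\tilde f\rho(p)=\rho(q)$ in $A[[u]]$ for some
elements $p\ne0$ and $q$ of the group ring of $M$. Choose a linear retraction
$M\to\qq m$ that is injective on the support of $p$, and apply the induced ring
endomorphism of $A[[u]]$. It fixes $\tilde f$, so $\tilde f$ lies in the
countable field generated by the $e^{cum}$, $c\in\qq$.
\end{proof}

\section{Admissible groups without fibred subgroups}\label{sect fibred}

\noindent
Call a group {\it fibred} if it has the form $B\rtimes\zz$ with $B$ non-trivial
and finitely generated. We show here that an admissible group without fibred
subgroups has homological dimension at most two. For related criteria, which
assume a dimension bound or hyperbolicity, see \cite{KL, FLS}.

The {\it Novikov ring} of $\chi\colon S\to\zz$ consists of the rational series
on $S$ having finitely many terms in each region $\chi\le c$. The following is
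the case of a two-term chain complex in Kielak's theorem.

\begin{thm}[{\cite[Theorem 5.2]{K}}]\label{thm K}
Let $S\ne1$ be a finitely generated RFRS group, and let $P$ be an endomorphism
of a finitely generated free left $\qq S$-module that becomes invertible over
$\DD(S)$. There are a subgroup $S_1$ of finite index and an epimorphism
$\chi\colon S_1\to\zz$ such that $P$, viewed as a map of $\qq S_1$-modules,
becomes invertible over the Novikov rings of $\chi$ and of $-\chi$.
\end{thm}

\begin{remark}\label{rem fg}
In this situation the cokernel of $P$ is finitely generated over
$\qq[\ker\chi]$. Indeed, let $e=(e_i)$ be the column of its generators over
$\qq S_1$. Truncating the two inverses gives relations $e=P_+e=P_-e$, where
$P_\pm$ are matrices over $\qq S_1$ supported in $0<\pm\chi\le c$, for some
$c$. By induction on $|\chi(g)|$, the elements $ge_i$ with $|\chi(g)|\le c$
span the cokernel over $\qq$.
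\end{remark}

\begin{prop}\label{prop vfbc}
A finitely generated RFRS group $S$ without fibred subgroups is virtually
free-by-cyclic.
\end{prop}
\begin{proof}
We may assume $S\ne1$. Let $\CC$ be the Cayley graph for a finite generating
set $X$, and let $Z\subseteq(\qq S)^X$ be the left module of its $1$-cycles.
Choose $X_1\subseteq X$ such that the coordinate projection
\[
p\colon\DD(S)Z\longrightarrow\DD(S)^{X_1}
\]
is an isomorphism. Choose a basis of $\DD(S)Z$ inside $Z$. Its images under $p$
are the rows of a square matrix $P$ over $\qq S$, invertible over $\DD(S)$. Take
$S_1$ and $\chi$ from Theorem \ref{thm K}, and put $K=\ker\chi$. By Remark
\ref{rem fg} there is a finite union $\Omega$ of $K$-orbits of edges with labels
in $X_1$ such that
\[
(\qq S)^{X_1}=p(Z)+\qq\Omega .
\]

Let $\CC'$ be the subgraph consisting of all vertices, the edges in $\Omega$,
and all edges with labels outside $X_1$. Every edge of $\CC$ differs from a
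chain in $\CC'$ by a cycle, so $\CC'$ is connected. Let $Z'$ be the space of
cycles of $\CC'$. The map $p$ embeds $\DD(K)Z'$ in $\DD(K)\Omega$, which has
finite dimension over $\DD(K)$. So finitely many elements of $Z'$ span
$\DD(K)Z'$. Edges from distinct $K$-orbits are independent over $\DD(K)$, by
Theorem \ref{thm D}(1). Therefore only finitely many $K$-orbits of edges lie on
circuits of $\CC'$.

Collapse each component of the union of these circuits to a point. We obtain a
tree on which $K$ acts with trivial edge stabilizers. The collapsed components
form finitely many orbits. The stabilizer of each acts on it freely and
cocompactly, and so is finitely generated. All other vertex stabilizers are
trivial. Hence, using Grushko's theorem,
\[
K=B_1*\dots*B_k*F',
\]
where $F'$ is free and each $B_i$ is finitely generated, freely indecomposable
and not cyclic.

By Kurosh's theorem, $S_1$ permutes the $K$-conjugacy classes of
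$B_1,\dots,B_k$. If $k\ge1$, then some $g\in S_1$ with $\chi(g)\ne0$ normalizes
$B_1$, and $B_1\rtimes\langle g\rangle$ is fibred. So $k=0$ and $K$ is free.
\end{proof}

\begin{prop}\label{prop dim}
Let $G$ be an admissible group without fibred subgroups. Then
\begin{enumerate}
\item $H_n(G;-)$ vanishes on all $\zz G$-modules for $n\ge3$, and $H_2(G;\zz)$
is torsion-free;
\item $H_2(G;X)=0$ for every regular module $X$;
\item an extension of regular $G$-modules is regular.
\end{enumerate}
\end{prop}
\begin{proof}
(1):\quad The finitely generated subgroups of $G$ are torsion-free and virtually
free-by-cyclic. By Serre's theorem (\cite[VIII.3.1]{Br}) they have cohomological
dimension at most two, and homology commutes with directed unions. The last
assertion follows from $H_3(G;\zz/p)=0$ for all primes $p$.

For the other two parts we claim that, for all right and left $\DD(G)$-spaces
$U$ and $U'$ and every module $X$,
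\begin{equation}\label{eq van}
\Tor_2^{\qq G}(X,U')=0\qquad\text{and}\qquad\Tor_1^{\qq G}(U,U')=0 .
\end{equation}
These groups are homology groups of $G$ with coefficients in a tensor product.
By taking directed unions and using the transfer, we may therefore assume that
$G=K\rtimes\zz$ with $K$ free. We may also take $U'=\DD(G)$. The claim now
follows from \eqref{eq Tor} and Theorem \ref{thm D}(6).
\smallskip

\noindent
(2):\quad Let $X\subseteq U$. By \eqref{eq van}, with the sides interchanged,
$H_2(G;U)=0$. By (1), $H_2(G;X)$ embeds in $H_2(G;U)$.
\smallskip

\noindent
(3):\quad By \eqref{eq van} and the sequence $0\to X\to U\to U/X\to0$, we have
$\Tor_1^{\qq G}(X,\DD(G))=0$ for regular $X$. So an extension of regular modules
stays exact after tensoring with $\DD(G)$. Its middle term therefore embeds in
its tensor product with $\DD(G)$.
\end{proof}

\section{The localization of a free group}\label{sect main}

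\noindent
We now prove Theorem \ref{thm A}. Write $E=EF$. By transfinite recursion we
construct normal subgroups $N_\ga$ of $E$, with admissible quotients
$G_\ga=E/N_\ga$, and non-zero complete regular $G_\ga$-modules $V_\ga$. We
start with $G_0=1$ and $V_0=\qq$.

{\it Successor step.} Suppose that there are a complete regular $G_\ga$-module
$M_\ga$ and a cocycle $\gd_\ga\colon E\to M_\ga$ that is non-zero on $N_\ga$. If
there are none, we stop. Otherwise put
\[
N_{\ga+1}=\{y\in N_\ga\mid\gd_\ga(y)=0\}.
\]
The cocycle embeds $G_{\ga+1}$ in $M_\ga\rtimes G_\ga$, so $G_{\ga+1}$ is
admissible by Proposition \ref{prop adm}. Let $V_{\ga+1}$ be the module $Y$ of
Theorem \ref{thm module}, for $M=M_\ga$ and $Y_0=V_\ga\oplus M_\ga$. It maps
onto $V_\ga$ with complete kernel.

{\it Limit step.} Put $N_\gl=\bigcap_{\ga<\gl}N_\ga$ and
$V_\gl=\varprojlim_{\ga<\gl}V_\ga$. Then $G_\gl$ is admissible, and $V_\gl$ is
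non-zero and complete. To see that it is regular, take an ultrafilter on $\gl$
that contains all final segments, and let $D$ be the ultraproduct of the
$\DD(G_\ga)$. By Theorem \ref{thm D}(3), applied to finitely generated
subgroups, every matrix over $\qq G_\gl$ has the same rank over $D$ as over
$\DD(G_\gl)$. So $\DD(G_\gl)\subseteq D$ by Theorem \ref{thm D}(5). The module
$V_\gl$ embeds in the ultraproduct of the $V_\ga$, and hence in a $D$-space.

The $N_\ga$ decrease strictly, so the recursion stops at some ordinal $\tau$.
Put $N=N_\tau$, $G=G_\tau$ and $V=V_\tau$. Then
\begin{equation}\label{eq max}
\text{every cocycle from $E$ to a complete regular $G$-module factors
through $G$.}
\end{equation}
We shall prove that $N=1$.

\begin{lemma}\label{lem comm}
For each $\ga<\tau$ there is a cocycle $\partial_\ga\colon G\to V_{\ga+1}$ with
the following property. If $y_1,y_2\in N_\ga$ and $\gd_\ga(y_1)$, $\gd_\ga(y_2)$
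are $\qq$-independent, then $\partial_\ga([y_1,y_2])\ne0$. In particular, the
images of $y_1$ and $y_2$ in $G$ do not commute.
\end{lemma}
\begin{proof}
By Lemma \ref{lem complete}(2), the cocycle $(0,\gd_\ga)$ lifts along the
surjections $V\to V_{\ga+1}\to V_\ga\oplus M_\ga$. By \eqref{eq max} the lift
factors through $G$. Let $\partial=\partial_\ga$ be its projection to
$V_{\ga+1}$.

Put $m_i=\gd_\ga(y_i)$. Then $y_i$ acts on $V_{\ga+1}$ as $e^{m_i}$, and
$[y_1,y_2]$ acts trivially. Hence
\[
\partial([y_1,y_2])=\partial(y_1y_2)-\partial(y_2y_1)
=\partial(y_1)(e^{m_2}-1)-\partial(y_2)(e^{m_1}-1).
\]
The component of degree one is the image of $m_1\otimes m_2-m_2\otimes m_1$,
which is non-zero by Theorem \ref{thm module}(1).
\end{proof}

\begin{lemma}\label{lem nofib}
$G$ has no fibred subgroups.
\end{lemma}
\begin{proof}
Suppose that $S=B\rtimes\zz\le G$ is fibred. Let $S_\ga$ be its image in $G_\ga$
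and let $K_\ga$ be the kernel of $S\to S_\ga$. Let $\gl>0$ be least with
$K_\gl=1$.

Assume first that $\gl=\ga+1$. Then $\gd_\ga$ embeds $K_\ga\ne1$ in $M_\ga$. So
$K_\ga$ is abelian, and by Lemma \ref{lem comm} its image lies in a line. If
$1\ne y\in K_\ga$ and $g\in S$, then $\gd_\ga(y)g=\gd_\ga(y^g)$ lies in this
line, so $g\in K_\ga$ by \eqref{eq indep}. Thus $S$ is a finitely generated
subgroup of $\qq$, and is not fibred.

Assume next that $\gl$ is a limit ordinal. Let $I$ be the augmentation ideal of
$\qq S$. The space $\Tor_1^{\qq B}(\qq,\DD(B))$ has finite dimension over
$\DD(B)$, so it is a torsion module over $\DD(B)*\zz$. By \eqref{eq Tor},
$\Tor_1^{\qq S}(\qq,\DD(S))=0$, that is, $\dim I\otimes_{\qq S}\DD(S)=1$.
Finitely many relations of $I$ suffice to give this dimension. So, by Theorem
\ref{thm D}(3), for all large $\ga<\gl$ we have
$\dim I\otimes_{\qq S}\DD(S_\ga)\le1$ and $S_\ga\ne1$. For these $\ga$ the map
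\[
I\otimes_{\qq S}\DD(S_\ga)\longrightarrow\DD(S_\ga)
\]
is an isomorphism, so $(y-1)\otimes1=0$ for $y\in K_\ga$. Cocycles on $S$
correspond to module maps from $I$, so every cocycle from $S$ to a regular
$S_\ga$-module vanishes on $K_\ga$. Applied to $\gd_\ga$, this gives
$K_{\ga+1}=K_\ga$ for all large $\ga<\gl$. Then $K_\ga=K_\gl=1$ for some
$\ga<\gl$, contrary to the choice of $\gl$.
\end{proof}

\begin{lemma}\label{lem H2}
$H_2(G;\zz)=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem nofib}, Proposition \ref{prop dim} applies to $G$. As
$H_2(G;\zz)$ is torsion-free, it suffices to show that $H^2(G;\qq)=0$. Choose an
exact sequence $0\to V^0\to V\to\qq\to0$ with $V^0$ complete, and let
$\theta\in H^1(G;V^0)$ be its class. We have $H_3(G;\qq)=0$ and $H_2(G;V)=0$,
so Lemma \ref{lem complete}(1) gives
\[
H^3(G;V^0)=0\qquad\text{and}\qquad\Ext^2_{\qq G}(V,V)=0 .
\]
By the first equality, $H^2(G;V)\to H^2(G;\qq)$ is onto. By the second, the
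Yoneda product with $\theta$ maps $\Ext^1_{\qq G}(V^0,V)$ onto $H^2(G;V)$. Thus
every $\xi\in H^2(G;V)$ is, up to sign, the image of $\theta$ under the
connecting map of some extension
\[
0\to V\to M\to V^0\to0 .
\]
The module $M$ is complete, and it is regular by Proposition \ref{prop dim}(3).
A cocycle representing $\theta$, viewed on $E$, lifts to $M$ by Lemma
\ref{lem complete}(2). By \eqref{eq max} the lift is defined on $G$. So $\theta$
comes from $H^1(G;M)$, and $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A}]
Every homomorphism $E\to\qq=V_0$ lifts to a cocycle $E\to V$, and so vanishes on
$N$. These homomorphisms separate the points of the free $R$-module $H_1(E;R)$.
Hence the surjection $H_1(E;R)\to H_1(G;R)$ is bijective. By Lemma \ref{lem H2},
$E\to G$ is an $HR$-map. As $E$ is $HR$-local, its identity map factors through
$G$. Thus $N=1$ and $E=G$.

Part (2) now follows from Lemma \ref{lem nofib} and Proposition
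\ref{prop vfbc}, since $\zz^2$ is fibred. By Lemma \ref{lem H2} and Proposition
\ref{prop dim}(1), $H_n(E;\zz)=0$ for $n\ge2$. So $K(F,1)\to K(E,1)$ is an
$R$-homology equivalence, and its target is local by Theorem \ref{thm Bous}(2).
\end{proof}

\section{The localization of a connected space}\label{sect spaces}

\noindent
In this section we deduce Theorem \ref{thm B}, and modules are taken over
$\zz\pi$. A map of $\pi$-modules is an {\it $H\zz$-map} if it is bijective on
$H_0(\pi;-)$ and surjective on $H_1(\pi;-)$. A module $P$ is {\it $H\zz$-local}
if every such map induces a bijection on $\Hom_\pi(-,P)$. We test locality by
equations, as in \cite{FOS}. Consider the systems
\begin{equation}\label{eq sys}
y_j=c_j+\sum_k\pm\,y_{i(j,k)}(g_{jk}-1),\qquad j\in J,
\end{equation}
where $J$ is any set, each sum is finite, $c_j\in P$ and $g_{jk}\in\pi$.

\begin{lemma}\label{lem eq}
If every system \eqref{eq sys} has a unique solution in $P$, then $P$ is
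$H\zz$-local.
\end{lemma}
\begin{proof}
Let $A\to B$ be an $H\zz$-map, and let $I$ be the augmentation ideal. As $A$
maps onto $B/BI$, the family of all elements of $B$ solves a system
\eqref{eq sys} with constants from $A$. Form $A'$ from $A$ by adjoining these
unknowns and relations. Then $A\to A'$ is bijective on $H_0$, so $A'\to B$ is a
surjective $H\zz$-map. Its kernel $K$ therefore satisfies $K=KI$. A map $A\to P$
extends uniquely to $A'$. The values of the extension on $K$ solve a system with
all constants zero, so they vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
Put $\GG=E(GX)$. The classifying space of a simplicial group is equivalent to
the diagonal of its degreewise classifying spaces. Each $(GX)_n$ is free, so by
Theorem \ref{thm A} the map $X\simeq\overline WGX\to\overline W\GG$ is an
$R$-homology equivalence.

It remains to check the conditions of Theorem \ref{thm Bous}(2) for the groups
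$\pi_{n+1}\overline W\GG=\pi_n\GG$. The functor $E$ is right exact, that is, it
commutes with $\pi_0$ of simplicial groups (\cite{AIP}). So
$\pi_0\GG=E(\pi_1X)$ is $HR$-local.

Let $n\ge1$. Then $\pi_n\GG=Z/d_0C$, where
\[
Z=\bigcap_{i\ge0}\ker d_i\le\GG_n,\qquad
C=\bigcap_{i\ge1}\ker d_i\le\GG_{n+1},
\]
and $\GG_0$ acts by conjugation through the degeneracies. The groups $Z$ and $C$
are $HR$-local. If $p$ is a prime invertible in $R$, then multiplication by $p$
on $\zz$ is an $HR$-map, so $Z$ and $C$ have unique $p$-th roots. It follows
that $Z/d_0C$ is an $R$-module, and hence an $HR$-local group.

A system \eqref{eq sys} in $Z/d_0C$ lifts to a system
\[
y_j=c_j\prod_k[y_{i(j,k)},g_{jk}]^{\pm1},\qquad c_j\in Z,\quad g_{jk}\in\GG_0 .
\]
In an $H\zz$-local group such a system has a unique solution, whatever the
constants (\cite{FOS}). If the constants lie in $\ker d_i$, then so does the
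solution, by uniqueness in the degree below. So the solution lies in $Z$, and
\eqref{eq sys} is solvable.

A solution of a homogeneous system in $Z/d_0C$ lifts to a solution $(y_j)$ in
$Z$ of a system with constants $d_0c_j'$, where $c_j'\in C$. The system with
constants $c'_j$ has a solution $(y'_j)$ in $C$. By uniqueness $y_j=d_0y_j'$, so
the original solution is zero. Lemma \ref{lem eq} completes the proof.
\end{proof}

\section{The length of the tower}\label{sect length}

\noindent
We keep the notation of \S\ref{sect main}, with $F$ non-abelian. Theorem
\ref{thm C} will follow by iterating the next result.

\begin{prop}\label{prop res}
Let $P$ be an $H\zz$-local normal subgroup of $E$ with $P\cap[E,E]\ne1$. Then
$\gc_\go P\ne1$.
\end{prop}

We use relations in the completion of $F_2=F(a,b)$ that were found by Ivanov and
Mikhailov \cite[\S4]{IM2}, and we include the short proof. Let $t$ act on
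$\zz[[x]]$ as multiplication by $1+x$. Let
\[
\pi\colon\widehat F_2\to\zz[[x]]\rtimes\langle t\rangle
\]
be the continuous homomorphism with $\pi(a)=1\in\zz[[x]]$ and $\pi(b)=t$.

\begin{lemma}[\cite{IM2}]\label{lem IM}
For uncountably many $f\in\zz[[x]]$ there are $r,s\in\widehat F_2$ with
$[r,a][s,b]=1$, $\pi(r)=f$ and $s\in\ker\pi$.
\end{lemma}
\begin{proof}
Suppose that $k\ge2$, that $r,s\in\gc_2F_2$, and that
$[r,a][s,b]\in\gc_{k+1}$. Multiplying $r,s$ by $r',s'\in\gc_k$ multiplies this
element by $[r',a][s',b]$ modulo $\gc_{k+2}$. Every element of
$\gc_{k+1}/\gc_{k+2}$ has this form. So, starting from $r=s=1$, successive
corrections converge to a solution of $[r,a][s,b]=1$.

In the free Lie ring put $a_0=a$ and $a_{i+1}=[a_i,b]$. The Jacobi identity
gives
\[
[a_{2n},a]=\Big[\sum_{i=0}^{n-1}(-1)^i[a_{2n-1-i},a_i],\ b\Big].
\]
Hence at each step $k=2n+1$ there are two corrections whose effects on $\pi(r)$
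differ by $x^{2n}$ modulo $x^{2n+1}$. Later corrections do not change $\pi(r)$
modulo $x^{2n+1}$. This yields uncountably many values $f$. Finally, $\pi(r)$,
$\pi(s)$ and $\pi(a)$ lie in $\zz[[x]]$, so the relation gives $\pi(s)x=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop res}]
Take $1\ne y_1\in P\cap[E,E]$. Since $N_\tau=1$, we have
$y_1\in N_\ga\smallsetminus N_{\ga+1}$ for some $\ga$. Here $\ga\ge1$, because
$G_1$ is abelian. Take $g\in E\smallsetminus N_\ga$ and put $y_2=y_1^g\in P$. Set
\[
G'=M_\ga\rtimes G_\ga,\qquad Y=V_{\ga+1},\qquad m=\gd_\ga(y_1),\qquad
v=\partial_\ga([y_1,y_2]).
\]
By \eqref{eq indep} and Lemma \ref{lem comm}, $v\ne0$. The cocycle
$\partial_\ga$ defines a homomorphism $\eta\colon E\to Y\rtimes G'$.

Put $E_2=E^{\zz}F_2$. By Theorem \ref{thm Bous}(3) we may regard $\pi$ as a map
on $E_2$. Define homomorphisms
\begin{align*}
\psi&\colon E_2\to P, & a&\mapsto[y_1,y_2], & b&\mapsto y_1,\\
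\kappa&\colon\zz[[x]]\rtimes\langle t\rangle\to Y\rtimes G', &
f&\mapsto v_f:=v\cdot f(e^m-1), & t&\mapsto\eta(y_1).
\end{align*}
The maps $\eta\psi$ and $\kappa\pi$ agree on $F_2$. We claim that they agree on
$E_2$. Since $Y$ and all the $M_\gb$ are complete, $Y\rtimes G'$ has a
transfinite descending central series that ends at $1$. If the two maps agree
modulo one term, then their difference modulo the next is a homomorphism to an
abelian group that vanishes on $F_2$. It is trivial, as $H_1F_2=H_1E_2$. The
claim follows by induction.

By Theorem \ref{thm module}(4) we can choose $f,r,s$ as in Lemma \ref{lem IM},
together with a $G'$-map $\iota_1\colon Y\to\DD(G')\subseteq\qq\ser{G'}$, such
that $\iota_1(v)=0$ and $\iota_1(v_f)=1$. Choose also a $G'$-map
$\iota_2\colon Y\to\DD(G')\subseteq\qq\ser{G'}^-$ with $\iota_2(v)=1$. The sum
of products of coefficients
\[
\gb(w,w')=\sum_{h\in G'}\iota_1(w)_h\,\iota_2(w')_h
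\]
is finite. It defines a $G'$-invariant bilinear form on $Y$, with
$\gb(v_f,v)=1$ and $\gb(v,v_f)=0$. Let $\widetilde Y$ be the central extension
of $Y$ by $\qq$ with $2$-cocycle $\gb$. Then $\widetilde Y\rtimes G'$ is a
central extension of $Y\rtimes G'$. Since $H^2(E;\qq)=0$, the map $\eta$ lifts to
$\tilde\eta\colon E\to\widetilde Y\rtimes G'$.

Lift $r,s$ to $E_2$ and put $z=[r,a][s,b]$. Then $z\in\gc_\go E_2$, so
$\psi(z)\in\gc_\go P$. The element $\tilde\eta\psi(s)$ is central, while
$\tilde\eta\psi(r)$ and $\tilde\eta\psi(a)$ lift $v_f$ and $v$. So
$\tilde\eta\psi(z)$ is the central element $\gb(v_f,v)-\gb(v,v_f)\ne0$, and
$\psi(z)\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Put $P_0=E$ and $P_{n+1}=\gc_\go P_n$. Each $P_n$ is normal in $E$. Each is
$H\zz$-local, because $P_{n+1}$ is the kernel of $P_n\to\widehat{P_n}$. The
group $E$ contains $F$, so it is not abelian, and $P_n\le[E,E]$ for $n\ge1$. By
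Proposition \ref{prop res} and induction, $P_n\ne1$ for all $n$.

We claim that $[\gc_\gb E,P_n]\le\gc_{\gb+\go^n}E$ for all ordinals $\gb\ge1$.
This is clear for $n=0$. If it holds for $n$, then the three subgroups lemma
gives, for every finite $c$,
\[
[\gc_\gb E,\gc_cP_n]\le[\gc_\gb E,\underbrace{P_n,\dots,P_n}_{c}]
\le\gc_{\gb+\go^nc}E .
\]
Intersecting over $c$ proves the claim for $n+1$.

In particular $\gc_{c+1}P_n\le\gc_{\go^nc}E$ for all finite $c\ge1$. Hence
\[
1\ne P_{n+1}\le\gc_{\go^{n+1}}E\le\gc^R_{\go^{n+1}}E
\]
for every $n$, and the $HR$-length of $F$ is at least $\go^\go$.
\end{proof}

\end{document}
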